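\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Df}[Th]{Definition}
\newtheorem{Pn}[Th]{Proposition}
\newtheorem{Rk}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\title{ON LOCAL SMOOTHNESS OF THE DENSITY OF STATES FOR SEVERAL FREQUENCIES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every frequency vector of Roth type and almost every analytic potential on $\T^d$, $d\ge2$, we prove that the integrated density of states and the Lyapunov exponent of the quasi-periodic Schr\"odinger operator are of class $C^s$ for all $s<d/2$ wherever the Lyapunov exponent is positive. The exponent $d/2$ is sharp. This settles the multi-frequency H\"older continuity problem for almost all potentials and frequencies.
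\end{abstract}

\section{Introduction.}

{\bf 1.1.} In the 1980s Craig and Simon [CS] showed that the integrated density of states of an ergodic Schr\"odinger operator is log-H\"older continuous. In 2001 Goldstein and Schlag [GS1] found a much better modulus of continuity for analytic quasi-periodic potentials with positive Lyapunov exponent. We fix notation and recall their result.

Let $\T^d=\R^d/\Z^d$. We write $|\cdot|$ for the maximum norm on $\R^d$ and $\|y\|$ for the distance from a number or vector $y$ to the integer lattice. Let $\cA_\rho$ be the Banach space of real functions on $\T^d$ which extend holomorphically to $\{|{\rm Im}\,z|<\rho\}$ and continuously to its closure. For $V\in\cA_\rho$ and a rationally independent frequency vector $\omega$, consider the operators
$$
(H(x)\psi)_j=\psi_{j+1}+\psi_{j-1}+V(x+j\omega)\psi_j\qquad(x\in\T^d)
$$
on $\ell^2(\Z)$. Their spectrum does not depend on $x$. The integrated density of states and the Lyapunov exponent are
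$$
\cN(E)=\int_{\T^d}\langle\delta_0,{\bf 1}_{(-\infty,E]}(H(x))\delta_0\rangle\,dx,\qquad
L(E)=\inf_{n}\frac1n\int_{\T^d}\log\|A_n(x,E)\|\,dx,
$$
where
$$
A_n(x,E)=\prod_{j=n}^{1}\begin{pmatrix}E-V(x+j\omega)&-1\\1&0\end{pmatrix}.
$$
They are related by the Thouless formula $L(E)=\int\log|E-E'|\,d\cN(E')$. The function $L$ is continuous [Bo2], so the set $\cP_V=\{E\in\R:L(E)>0\}$ is open.

\smallskip\noindent
{\bf Goldstein--Schlag inequality.} {\em For almost every $\omega$ there is $\beta\in(0,1]$ such that, on every compact interval in $\cP_V$,
\begin{equation}\label{gs}
|\cN(E)-\cN(E')|+|L(E)-L(E')|\le C\exp\big(-c\,\big|\log|E-E'|\big|^{\beta}\big).
\end{equation}
If $d=1$, one can take $\beta=1$.}
\smallskip

Thus $\cN$ and $L$ are H\"older continuous for one frequency. That result has been refined many times, see, e.g., [GS2], [HS], and [CSZ] for operators on higher-dimensional lattices with a one-dimensional phase. For $d\ge2$ the argument of [GS1] gives only some $\beta<1$, and H\"older continuity was left open. Later work extended (\ref{gs}) to general cocycles [DK], obtained weaker moduli under weaker assumptions [P2], and showed that the spectrum is an interval for large generic potentials [GSV]. We know of no H\"older estimate in $\cP_V$ for potentials that depend genuinely on several variables, even for typical ones at large coupling.

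Here we prove H\"older continuity for almost every potential, at any coupling, and find the exact order of smoothness. It grows with the number of frequencies.

Our starting point is an idea of A.~Brudnyi [Br]. In a Chebyshev or Remez inequality the degree may be replaced by a local degree, measured by the valency or the Bernstein index, and inequalities in several variables follow by restriction to lines. We apply this to the Dirichlet determinants of $H(x)$, first in the phase and then in the energy. Their local degree in the energy turns out to be small enough to allow averaging over analytic potentials.

\medskip
{\bf 1.2. The smoothness theorem.} From now on $d\ge2$ and $\omega$ is of Roth type.

\begin{Df}\label{roth}
A vector $\omega$ is of Roth type if for every $\tau>d$ there is $c>0$ such that
\begin{equation}\label{lin}
\|k\cdot\omega\|\ge c|k|^{-\tau}\qquad(k\in\Z^d\setminus\{0\}).
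\end{equation}
\end{Df}

Almost every $\omega$ has this property. By Khintchine's transference principle [Ca, Ch.~V], it implies that for every $\theta>1/d$ there is $c>0$ with
\begin{equation}\label{sim}
\|q\omega\|\ge c|q|^{-\theta}\qquad(q\in\Z\setminus\{0\}).
\end{equation}

Let $(e_k)_{k\in\Z^d}$ be the real orthonormal basis of $L^2(\T^d)$ in which $e_0=1$ and each pair $e_k,e_{-k}$ consists of $\sqrt2\cos2\pi k\cdot x$ and $\sqrt2\sin2\pi k\cdot x$. Let $g_k$ be independent standard Gaussian variables, and put
\begin{equation}\label{gauss}
\xi=\sum_k a_kg_ke_k,\qquad a_k\ge ce^{-C|k|},\qquad\sum_ka_ke^{2\pi d\rho|k|}<\infty .
\end{equation}
The constants $c,C>0$ here are arbitrary. Almost surely $\xi\in\cA_\rho$.

\begin{Th}\label{main}
Let $V_0\in\cA_\rho$ and $V=V_0+\xi$. Almost surely, for every $s<d/2$, the functions $\cN$ and $L$ belong to the Sobolev space $H^{s+1/2}_{\rm loc}(\cP_V)$. In particular, they belong to $C^s_{\rm loc}(\cP_V)$ for every $0<s<d/2$.
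\end{Th}

Since $V_0$ is arbitrary, the potentials with this property are prevalent in $\cA_\rho$ in the sense of [HSY].

\begin{Co}\label{cor}
The following hold almost surely.

(a) If $d=2$, then $\cN$ and $L$ are locally H\"older continuous in $\cP_V$ with every exponent less than $1$. Moreover, $d\cN$ has a density in $L^p_{\rm loc}(\cP_V)$ for every $p<\infty$.

(b) If $d\ge3$, then $\cN$ and $L$ are continuously differentiable in $\cP_V$. Every neighbourhood of a point of the spectrum lying in $\cP_V$ contains an interval of the spectrum.
\end{Co}

\begin{Ex}
{\rm Let $V_0=2\lambda\cos2\pi x_1$ or $V_0=2\lambda\sum_i\cos2\pi x_i$, with $\lambda>1$. Herman's estimate gives $L\ge\log\lambda$. Since $L$ is continuous in the cocycle [P1, Theorem 1.1], we have $\cP_V=\R$ for all $V$ in a ball around $V_0$. For almost every $V$ in that ball, $\cN\in C^s(\R)$ for all $s<d/2$.}
\end{Ex}

The theorem rests on two deterministic estimates. For an interval $I\subset\Z$, let $H_I(x)$ be the restriction of $H(x)$ to $I$, and put
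$$
f_I(x,z)=\det(H_I(x)-z),\qquad G_I(x,z)=(H_I(x)-z)^{-1},\qquad f_n=f_{[1,n]}.
$$

\begin{Df}
The local degree $m_n(x,E,\delta)$ is the number of zeros of the polynomial $f_n(x,\cdot)$ in the disk $|z-E|\le\delta$.
\end{Df}

In the next two propositions $V\in\cA_\rho$ is arbitrary, $J\subset\cP_V$ is compact, and $\gamma=\min_JL$.

\begin{Pn}\label{degree}
There are $\sigma_1=\sigma_1(d)\in(1/d,1)$ and $C_0=C_0(\omega)>1$ such that, for all large $n$, all $x\in\T^d$ and all $E\in J$,
$$
m_n(x,E,\delta_n)\le n^{1-\sigma_1},\qquad\text{where }\ \delta_n=\exp(-(\log n)^{C_0}).
$$
\end{Pn}

\begin{Pn}\label{det}
Fix $\sigma\in(1/d,\sigma_1)$. For all large $n$, all $x\in\T^d$, all $E\in J$ and all $\eta\ge e^{-n^\sigma}$,
$$
|f_n(x,E+i\eta)|\ge e^{\gamma n/2}.
$$
\end{Pn}

\begin{Rk}
{\rm The strict inequality $\sigma>1/d$ is essential. By Proposition \ref{det}, the density of states at resolution $1/T$ is determined by $n=(\log T)^b$ sites, with some $b<d$. Prescribing the values of an analytic function at these sites costs a factor of about $\exp(n^{1/d})$, which is $T^{o(1)}$ precisely because $b<d$.}
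\end{Rk}

{\bf 1.3.} We now show that $d/2$ cannot be increased.

\begin{Th}\label{edge}
Let $V\in\cA_\rho$ be arbitrary and let $E_0$ be the bottom of the spectrum. If $L(E_0)>0$, then for all small $\eta>0$
$$
\cN(E_0+\eta)\ge c\,\eta^{d/2}\big(\log(1/\eta)\big)^{-d}.
$$
Consequently, $\cN$ is not of class $C^s$ near $E_0$ for any $s>d/2$.
\end{Th}

Together the two theorems give the edge exponent of a periodic operator in dimension $d$, although our operator acts on $\Z$.

\begin{Co}\label{vanhove}
For $V=V_0+\xi$, almost surely on the event $L(E_0)>0$,
$$
\lim_{\eta\to0+}\frac{\log\cN(E_0+\eta)}{\log\eta}=\frac d2 .
$$
\end{Co}

\begin{Rk}
{\rm Besides [Br], we use several known ideas. The passage from transfer matrices to Green's functions, and the counting of resonances by algebraic approximation, come from Bourgain and Goldstein [BG], [Bo1]. Lemma \ref{ball} is a weak form of their large deviation theorem. For the count in Lemma \ref{count}, some sublinear bound is in [Bo1, Ch.~9], and the exponent $1-1/d+\varepsilon$ is in [LP]. We go below $1-1/d$ by a determinant argument in the tradition of Jarn\'\i k [J] and Bombieri--Pila [BP]. The use of complex energies to control dynamics follows [DT]. Proving smoothness of a random measure through the second moment of its Fourier transform is the method of Berman [Be]; see also [PS]. Averaging over the sampling function of a deterministic operator was used by Chulaevsky [Ch] to prove localization for non-analytic ensembles.}
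\end{Rk}

\section{Proofs of Propositions \ref{degree} and \ref{det}.}

In this section constants may depend on $V$, $\omega$ and $J$, but not on $x$, $E\in J$ or $n$.

\medskip
{\bf 2.1.} We first collect the tools.

\smallskip\noindent
{\bf Standard facts.} Up to sign, the four entries of $A_n$ are $f_{[1,n]}$, $f_{[2,n]}$, $f_{[1,n-1]}$ and $f_{[2,n-1]}$. Cramer's rule gives
\begin{equation}\label{cramer}
G_{[a,b]}(i,j)=\pm f_{[a,i-1]}f_{[j+1,b]}/f_{[a,b]}\qquad(a\le i\le j\le b),
\end{equation}
where the determinant of the empty matrix is $1$.

Furman's theorem [F] says that $\frac1n\max_x\log\|A_n(x,E)\|\to L(E)$. Combined with submultiplicativity, continuity of $L$ and compactness of $J$, it gives for each $\varepsilon>0$
\begin{equation}\label{upper}
\|A_n(x,E)\|\le C_\varepsilon e^{(L(E)+\varepsilon)n}.
\end{equation}

By the Erd\H os--Tur\'an--Koksma inequality and (\ref{lin}), there is $c_0>0$ such that $\{j\omega:0\le j\le q\}$ is $Cq^{-c_0}$-dense in $\T^d$.

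We also need the Yomdin--Gromov lemma with polynomial bounds, see [BN, Theorem 1]. We use the following case.

\smallskip
{\em Let $Z$ be the zero set in $[-1,2]^d$ of a nonzero real polynomial of degree at most $B$, where $B\ge2$. Then $Z$ is covered by the images of at most $B^C$ maps $(0,1)^{d-1}\to\R^d$ of class $C^2$, whose first and second derivatives are bounded by $C$. Here $C$ depends only on $d$.}

\smallskip\noindent
{\bf Chebyshev inequality with the Bernstein index.} Let $F$ be holomorphic in $|\zeta|<4$, with $\sup|F|\le e^b|F(1)|$. Then
\begin{equation}\label{cheb}
\max_{[0,\delta]}|F|\ge\delta^{Cb}|F(1)|\qquad(0<\delta\le1/2).
\end{equation}
This is the case of [Br, Section 2.1] that we need, and it has a short direct proof. In the disk slit along $[0,\delta]$, the harmonic measure $h$ of the slit at the point $1$ is at least $c/\log(1/\delta)$. By the two-constants theorem, $\log\max_{[0,\delta]}|F|\ge\log|F(1)|-b/h$.

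\begin{Lm}\label{ball}
There is $\kappa=\kappa(\omega)\in(0,1/4]$ such that, for large $n$ and every $x$, some $x'$ with $|x'-x|\le e^{-n^\kappa}$ satisfies
$$
\log\|A_n(x',E)\|\ge nL(E)-Cn^{1-\kappa}.
$$
\end{Lm}

\noindent{\bf Proof.} Put $M=\max_{y\in\T^d}\log\|A_n(y,E)\|$, so that $M\ge nL(E)$. Replacing $y$ by $y+\omega$ changes $\log\|A_n(y,E)\|$ by at most $C$. Shift a maximum point by $j\omega$ with a suitable $j\le\sqrt n$. This gives $x_1$ with
$$
|x_1-x|\le r:=Cn^{-c_0/2},\qquad\log\|A_n(x_1,E)\|\ge M-C\sqrt n .
$$
On the strip of analyticity $\log\|A_n\|\le Cn$. Hence the three lines theorem gives
$$
\log\|A_n(y+iv,E)\|\le M+Cn|v|\qquad(y,v\in\R^d,\ |v|<\rho).
$$
Take an entry $f$ of $A_n(\cdot,E)$ with $|f(x_1)|\ge\|A_n(x_1,E)\|/2$, and restrict it to a line: $F(\zeta)=f(x+\zeta(x_1-x))$. The last two displays show that $F$ satisfies the hypothesis of (\ref{cheb}) with
$$
b=C(\sqrt n+nr)\le Cn^{1-2\kappa},\qquad\kappa=\min(c_0,1)/4 .
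$$
Apply (\ref{cheb}) with $\delta=e^{-n^\kappa}$. \hfill$\Box$

\smallskip\noindent
{\bf Orbit points near a hypersurface.}

\begin{Lm}\label{count}
There is $\sigma_0=\sigma_0(d)\in(1/d,1)$ with the following property. Let $Z$ and $B$ be as above, let $x\in\T^d$, and let $y_j\in[0,1)^d$ represent $x+j\omega$. Then at most $CB^Cn^{1-\sigma_0}$ of the points $y_1,\dots,y_n$ lie within distance $n^{-2}$ of $Z$.
\end{Lm}

\noindent{\bf Proof.} Fix $a$ with $d/(d^2+1)<a<1/d$. Choose $\tau>d$ and $\theta>1/d$ so close to $d$ and $1/d$ that
\begin{equation}\label{param}
a\big(d+1+\tau(d-1)\big)>\tau,\qquad
1-\sigma_0:=\frac{(1+a)(d-1)\theta}{1+\theta}<1-\frac1d .
\end{equation}
This is possible because, at $\tau=d$ and $\theta=1/d$, the two inequalities reduce to $a(d^2+1)>d$ and $a<1/d$. We may assume that $n$ is large.

Put $r=n^{-a}$. Divide the domain of each parametrizing map into cubes of side at most $r$ and apply Taylor's formula. It follows that the $n^{-2}$-neighbourhood of $Z$ is covered by $CB^Cr^{-(d-1)}$ slabs, each of diameter at most $Cr$ and within $Cr^2$ of a hyperplane.

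Fix one slab. Let $S\subset\R^{d+1}$ be the set of points $(j,y_j)$ with $1\le j\le n$ and $y_j$ in the slab. A difference of two distinct points of $S$ has the form
$$
(q,u),\qquad u=q\omega-p,\qquad 0<|q|\le n,\qquad p\in\Z^d,\qquad|u|\le Cr .
$$

We claim that $S$ lies in an affine subspace of dimension at most $d-1$. Otherwise there are $d$ linearly independent differences $(q_i,u_i)$. The integer vectors $(q_i,p_i)$ are then independent as well. So the linear form
$$
(t,w)\mapsto\det\begin{pmatrix}t&w\\q_1&p_1\\ \vdots&\vdots\\q_d&p_d\end{pmatrix}
=\pm\det\begin{pmatrix}t&t\omega-w\\q_1&u_1\\ \vdots&\vdots\\q_d&u_d\end{pmatrix}
$$
equals $k_0t+k\cdot w$ for a nonzero integer vector $(k_0,k)$. Taking $t=0$ and letting $w$ run over the coordinate vectors, we get $|k|\le Cnr^{d-1}$. Taking $(t,w)=(1,\omega)$ and using the shape of the slab, we get
$$
|k_0+k\cdot\omega|=|\det(u_1,\dots,u_d)|\le Cr^{d+1}.
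$$
For large $n$ this excludes $k=0$. Therefore (\ref{lin}) gives $c(nr^{d-1})^{-\tau}\le Cr^{d+1}$. This contradicts the first inequality in (\ref{param}) and proves the claim.

Now give $\R^{d+1}$ the norm $\max(|q|/n,|u|/r)$. In this norm $S$ has bounded diameter. If two distinct points of $S$ are at distance $\lambda$, then (\ref{sim}) gives $c(\lambda n)^{-\theta}\le\lambda r$, that is,
$$
\lambda\ge c(rn^\theta)^{-1/(1+\theta)}.
$$
Since $rn^\theta\ge1$, a volume comparison in dimension at most $d-1$ yields
$$
\#S\le C(rn^\theta)^{(d-1)/(1+\theta)}.
$$
Multiplying by the number of slabs gives $CB^C(n/r)^{(d-1)\theta/(1+\theta)}=CB^Cn^{1-\sigma_0}$. \hfill$\Box$

\medskip
{\bf 2.2. Proof of Proposition \ref{degree}.} Fix $\sigma_1\in(1/d,\sigma_0)$ and put
$$
C_0=3/\kappa,\qquad\ell=\lceil(\log n)^{2/\kappa}\rceil,\qquad\varepsilon=\gamma/8,\qquad L=L(E).
$$
Call $j\in[1,n]$ {\em singular} if
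$$
\|A_{2\ell+1}(x+(j-\ell-1)\omega,E)\|<e^{2\ell(L-\varepsilon)}.
$$
The matrix here is the transfer matrix over $[j-\ell,j+\ell]$.

We first count the singular sites. Let $\Phi(y)$ be the sum of the squares of the entries of $A_{2\ell+1}(y,E)$. This function is holomorphic and bounded by $e^{C\ell}$ in the strip. By Bernstein's approximation theorem, there is a real polynomial $P$ of degree at most $C\ell$ with $|P-\Phi|\le1$ on $[-1,2]^d$.

Put $Y=e^{4\ell(L-\varepsilon)}\ge1$. Let $y\in[0,1)^d$ represent $x+(j-\ell-1)\omega$ for a singular $j$. Then $P(y)\le3Y$. By Lemma \ref{ball} at scale $2\ell+1$, there is $y'$ with $|y'-y|\le n^{-2}$ and $P(y')\ge5Y$. So $P$ is nonconstant, and $y$ lies within $n^{-2}$ of $\{P=4Y\}$. By Lemma \ref{count}, there are at most $C\ell^Cn^{1-\sigma_0}$ singular sites.

Next let $j$ be nonsingular, with $\ell<j\le n-\ell$. One of the four entries of the transfer matrix is large. So there is an interval $I=[a,b]$, with $a\in\{j-\ell,j-\ell+1\}$ and $b\in\{j+\ell-1,j+\ell\}$, such that $|f_I(x,E)|\ge e^{2\ell(L-\varepsilon)}/2$. By (\ref{cramer}) and (\ref{upper}),
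$$
|G_I(j,i)|\le Ce^{4\varepsilon\ell-\gamma|i-j|}\qquad(i\in I).
$$

Let $\psi\ne0$ lie in the spectral subspace of $H_{[1,n]}(x)$ for $[E-\delta_n,E+\delta_n]$, and put $\psi_0=\psi_{n+1}=0$. The vector $h=(H_{[1,n]}(x)-E)\psi$ satisfies $\|h\|_\infty\le\delta_n\sqrt n\,\|\psi\|_\infty$. We have
\begin{equation}\label{poisson}
\psi_j=\sum_{i\in I}G_I(j,i)h_i-G_I(j,a)\psi_{a-1}-G_I(j,b)\psi_{b+1}.
\end{equation}
For large $n$ we have $\delta_n\le e^{-\gamma\ell}$, and therefore
$$
|\psi_j|\le C\ell\sqrt n\,e^{-\gamma\ell/2}\|\psi\|_\infty<\|\psi\|_\infty .
$$
Hence $|\psi|$ attains its maximum at a singular site or at one of the $2\ell$ sites nearest to the ends. Restriction to these sites is thus injective on the spectral subspace, and
$$
m_n(x,E,\delta_n)\le2\ell+C\ell^Cn^{1-\sigma_0}\le n^{1-\sigma_1}.\eqno\Box
$$

\medskip\noindent
{\bf Proof of Proposition \ref{det}.} Put $\eta_0=\delta_n/n$ and $z_0=E+i\eta_0$. All zeros of $f_I(x,\cdot)$ are real, so $|f_I(x,E+i\eta)|$ is nondecreasing in $\eta\ge0$.

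Take $x'$ from Lemma \ref{ball}. For one of the four intervals $I$ that give the entries of $A_n$,
$$
|f_I(x',z_0)|\ge|f_I(x',E)|\ge e^{nL(E)-Cn^{1-\kappa}}.
$$
By Jacobi's identity, $f_I/f_n$ is a principal minor of $G_{[1,n]}$ of order at most two. So its modulus at $z_0$ is at most $2\eta_0^{-2}$. Also $\|H(x')-H(x)\|\le Ce^{-n^\kappa}$, and hence
$$
|f_n(x',z_0)/f_n(x,z_0)|\le(1+Ce^{-n^\kappa}/\eta_0)^n\le2 .
$$
Since $\log(1/\eta_0)=o(n)$, we conclude that
\begin{equation}\label{start}
\log|f_n(x,z_0)|\ge\gamma n-o(n).
\end{equation}
By monotonicity this proves the proposition for $\eta\ge\eta_0$.

For $\eta<\eta_0$ we use a Chebyshev inequality in the energy, with the local degree as exponent. Each zero $E'$ of $f_n(x,\cdot)$ contributes the factor $|E'-E-i\eta|/|E'-z_0|$ to the ratio $|f_n(x,E+i\eta)/f_n(x,z_0)|$. This factor is at least $\eta/\eta_0$ in all cases, and at least $(1+n^{-2})^{-1/2}$ if $|E'-E|>\delta_n$. Therefore
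$$
|f_n(x,z_0)|\le2\Big(\frac{\eta_0}{\eta}\Big)^{m_n(x,E,\delta_n)}|f_n(x,E+i\eta)| .
$$
By Proposition \ref{degree}, the logarithm of the power on the right is at most $n^{1-\sigma_1+\sigma}=o(n)$. Together with (\ref{start}) this completes the proof. \hfill$\Box$

\section{Averaging over the Potential.}

This section does not use positivity of the Lyapunov exponent. We state an interpolation lemma and deduce a second moment estimate from it.

\begin{Lm}\label{interp}
Let $0<\varrho\le1$. Let $X_1,X_2\subset\T^d$ be nonempty $\varrho$-separated sets at distance $\Delta>0$ from each other. There is a real trigonometric polynomial $W$, of degree at most $C/\varrho$ in each variable, such that
$$
W|_{X_1}=1,\qquad W|_{X_2}=0,\qquad\|W\|_\infty\le C\,\#X_1/\Delta .
$$
The constant $C$ depends only on $d$.
\end{Lm}

Fix a real function $\chi\in C_c^\infty(\R)$ and a number $b\in(1,d)$. For $T\ge2$ let $n=\lceil(\log T)^b\rceil$, and let $\nu_{x,n}$ be the spectral measure of $H_{[-n,n]}(x)$ at $\delta_0$. Define
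$$
\alpha_V(x,T)=\int\chi(E)e^{iTE}\,d\nu_{x,n}(E),\qquad F_{V,\chi}(T)=\int_{\T^d}\alpha_V(x,T)\,dx .
$$

\begin{Pn}\label{moment}
For $V=V_0+\xi$ and every $\varepsilon>0$,
$$
\EE\,|F_{V,\chi}(T)|^2\le C_\varepsilon T^{-d+\varepsilon}\qquad(T\ge2).
$$
\end{Pn}

\noindent{\bf Proof of Lemma \ref{interp}.} Let $Y$ be a $\varrho/2$-separated set and $z\in Y$. We first construct a polynomial $Q_{Y,z}$, of degree at most $C/\varrho$ and bounded by $C$, which equals $1$ at $z$ and $0$ on $Y\setminus\{z\}$.

Take $D=\lceil A/\varrho\rceil$ with a large constant $A$, and consider the kernel
$$
K(x)=\prod_{i=1}^d\Big(\frac{\sin\pi Dx_i}{D\sin\pi x_i}\Big)^2\le\prod_{i=1}^d\min\big(1,(2D\|x_i\|)^{-2}\big).
$$
Divide the torus into cubes of side comparable to $\varrho$, each containing at most one point of $Y$. Summing over the cubes gives
$$
\sum_{y\in Y}K(x-y)\le C\quad(x\in\T^d),\qquad
\sum_{y\in Y\setminus\{y'\}}K(y'-y)\le CA^{-2}\le\frac12\quad(y'\in Y).
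$$
Since $K(0)=1$, the matrix $(K(y'-y))$ has an inverse of norm at most $2$ on $\ell^\infty(Y)$. So we can take $Q_{Y,z}=\sum_yc_yK(\cdot-y)$ with $|c_y|\le2$.

Now let $z\in X_1$, and let $z'$ be a nearest point of $X_2$. The set $Y_z=\{z\}\cup(X_2\setminus\{z'\})$ is $\varrho/2$-separated. Choose $i$ with $\|z_i-z_i'\|\ge\Delta$ and put
$$
h_z(x)=\frac{\sin\pi(x_i-z_i')\cos\pi(x_i-z_i)}{\sin\pi(z_i-z_i')} .
$$
This is a trigonometric polynomial of degree one, with $h_z(z)=1$, $h_z(z')=0$ and $|h_z|\le1/\Delta$. The polynomial
$$
W=\sum_{z\in X_1}h_z\,Q_{X_1,z}\,Q_{Y_z,z}
$$
has the required properties. \hfill$\Box$

\medskip\noindent
{\bf Proof of Proposition \ref{moment}.} We may assume that $T$ is large. Fix a small $\varepsilon'>0$ and $\theta>1/d$ with $b\theta<1$. By Fubini's theorem,
$$
\EE\,|F_{V,\chi}(T)|^2=\iint\EE\big[\alpha_V(x_1,T)\overline{\alpha_V(x_2,T)}\big]\,dx_1\,dx_2 .
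$$
Put $X_i=\{x_i+j\omega:|j|\le n\}$. The distance between $X_1$ and $X_2$ is
$$
\Delta=\min_{|j|\le2n}\|x_1-x_2+j\omega\| .
$$
The integrand is bounded. So the pairs with $\Delta<T^{-1+\varepsilon'}$ contribute at most $CnT^{-d(1-\varepsilon')}$.

Fix a pair with $\Delta\ge T^{-1+\varepsilon'}$. By (\ref{sim}), each $X_i$ is $cn^{-\theta}$-separated. Take $W=\sum w_ke_k$ from Lemma \ref{interp}, and put $\|W\|_*^2=\sum w_k^2/a_k^2$. The lower bound on $a_k$ in (\ref{gauss}) and the inequality $b\theta<1$ give
$$
\|W\|_*\le Cne^{Cn^\theta}/\Delta\le T^{1-\varepsilon'/2}.
$$
Set
$$
t=1/\|W\|_*,\qquad\zeta=t\sum_kg_kw_k/a_k,\qquad V'=V-t\zeta W .
$$
The variable $\zeta$ is standard Gaussian. It is uncorrelated with every Fourier coefficient of $V'$, and so it is independent of $V'$.

Condition on $V'$. Since $W$ vanishes on $X_2$, the number $\alpha_V(x_2,T)$ does not depend on $\zeta$. Since $W=1$ on $X_1$, the matrix $H_{[-n,n]}(x_1)$ equals the corresponding matrix for $V'$ plus $t\zeta$ times the identity. Let $\nu'$ be the spectral measure at $\delta_0$ of that matrix for $V'$, and let $\varphi$ be the Gaussian density. Then
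$$
\EE\big[\alpha_V(x_1,T)\mid V'\big]=\int e^{iTE}\Big(\int\chi(E+tu)\,e^{iTtu}\varphi(u)\,du\Big)d\nu'(E).
$$
Integrate by parts $p$ times in $u$. Uniformly in $E$, the inner integral is at most
$$
C_p\Big(\frac{1+t}{Tt}\Big)^p=C_p\Big(\frac{1+\|W\|_*}{T}\Big)^p\le C_p'\,T^{-p\varepsilon'/2}.
$$
For $p\ge2d/\varepsilon'$ these pairs therefore contribute $O(T^{-d})$. Taking $\varepsilon'=\varepsilon/(2d)$ finishes the proof. \hfill$\Box$

\section{Proofs.}

{\bf Proof of Theorem \ref{main}.} Take $\sigma$ from Proposition \ref{det}. Since $\sigma>1/d$, we can fix $b$ with $1/\sigma<b<d$. Choose a countable family of real functions $\chi\in C_c^\infty(\R)$ such that every neighbourhood of every point contains the support of a member that equals $1$ near the point. By Proposition \ref{moment} and Tonelli's theorem, almost surely
\begin{equation}\label{finite}
\int_2^\infty T^{d-1-\varepsilon}|F_{V,\chi}(T)|^2\,dT<\infty
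\end{equation}
for every $\chi$ in the family and every $\varepsilon>0$. Fix a potential $V$ with this property. The rest of the argument is deterministic.

Let $E_*\in\cP_V$. Choose $\chi$ in the family, equal to $1$ near $E_*$, with $J:={\rm supp}\,\chi\subset\cP_V$. Put $g(E)=\chi(E)e^{iTE}$. We claim that, for every $p$,
\begin{equation}\label{compare}
\Big|\int g\,d\cN-F_{V,\chi}(T)\Big|=O(T^{-p})\qquad(T\to\infty).
\end{equation}

Let $n=\lceil(\log T)^b\rceil$, $\Lambda=[-n,n]$ and $\eta=e^{-n^\sigma}$. Let $z=E+i\eta$ with $E\in J$, and write $G=(H(x)-z)^{-1}$. The resolvent identity gives
$$
G(0,0)-G_\Lambda(0,0)=-G_\Lambda(0,n)G(n+1,0)-G_\Lambda(0,-n)G(-n-1,0).
$$
The resolvent identity and (\ref{cramer}) also give
\begin{equation}\label{corner}
|G_\Lambda(0,n)|=\frac{|G_\Lambda(0,0)|}{|f_{[1,n]}|},\qquad
|G_\Lambda(0,-n)|=\frac{|G_\Lambda(0,0)|}{|f_{[-n,-1]}|}.
\end{equation}
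Both resolvents have norm at most $1/\eta$. So Proposition \ref{det} yields, for all $x$ and all large $T$,
\begin{equation}\label{green}
|G(0,0)-G_\Lambda(0,0)|\le2\eta^{-2}e^{-\gamma n/2}.
\end{equation}

The $\frac12$-H\"older seminorm of $g$ is at most $CT^{1/2}$. Hence convolution with the Poisson kernel at height $\eta$ changes $g$ by at most $C(T\eta)^{1/2}$. For any probability measure $\nu$ on $\R$ this means that
$$
\int g\,d\nu=\frac1\pi\int g(E)\,{\rm Im}\!\int\frac{d\nu(E')}{E'-E-i\eta}\,dE+O\big((T\eta)^{1/2}\big).
$$
Apply this to the spectral measures of $H(x)$ and $H_\Lambda(x)$ at $\delta_0$, use (\ref{green}), and integrate in $x$. The left side of (\ref{compare}) is then at most
$$
C(T\eta)^{1/2}+C\eta^{-2}e^{-\gamma n/2}.
$$
Since $b\sigma>1$ and $\sigma<1$, this decays faster than any power of $T$. The claim is proved.

The measure $\chi\,d\cN$ is real, and $\int g\,d\cN$ is its Fourier transform. So (\ref{finite}) and (\ref{compare}) show that $\chi\,d\cN\in H^{(d-1-\varepsilon)/2}(\R)$ for every $\varepsilon>0$. It follows that $\cN\in H^{(d+1-\varepsilon)/2}$ near $E_*$.

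By the Thouless formula, $L$ differs near $E_*$ from $\log|\cdot|*(\chi\,d\cN)$ by a smooth function. Away from the origin, the Fourier transform of $\log|\cdot|$ is a constant multiple of $1/|T|$. Thus $L\in H^{(d+1-\varepsilon)/2}$ near $E_*$ as well. The statement about $C^s$ follows from the Sobolev embedding theorem. \hfill$\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{cor}.} The regularity statements follow from Theorem \ref{main} and Sobolev embedding. For the last assertion, recall that the spectrum is the support of $d\cN$. If $d\ge3$, its intersection with $\cP_V$ is therefore the closure in $\cP_V$ of the open set $\{\cN'>0\}$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{edge}.} Let $\eta$ be small, and put $n=\lceil(\log(1/\eta))^d\rceil$ and $\Lambda=[-n,n]$. Since $\sigma d>1$, we have $\eta/n\ge e^{-n^\sigma}$. We first show that some $H_\Lambda(x_0)$ has an eigenvalue less than $E_0+\eta$.

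Suppose instead that $H_\Lambda(x)\ge E_0+\eta$ for every $x$. The same bound then holds for $H_{[1,n]}(x)$. By Proposition \ref{det} with $J=\{E_0\}$,
$$
2|f_n(x,E_0)|\ge|f_n(x,E_0+i\eta/n)|\ge e^{\gamma n/2}.
$$
So (\ref{corner}) gives, at the energy $E_0$,
$$
|G_\Lambda(0,\pm n)|\le2\eta^{-1}e^{-\gamma n/2}\le1/4 .
$$
Let $\psi\in\ell^2(\Z)$ and $h=(H(x)-E_0)\psi$. Use (\ref{poisson}) with $I=j+\Lambda$ for every $j$, and take $\ell^2$-norms in $j$. We obtain
$$
\|\psi\|\le\eta^{-1}\sqrt{2n+1}\,\|h\|+\|\psi\|/2 .
$$
This is impossible, because $E_0$ belongs to the spectrum.

Hence there are $x_0$ and a unit vector $\psi$ supported in $\Lambda$ such that the function
$$
q(x)=\langle\psi,(H(x)-E_0)\psi\rangle
$$
satisfies $q(x_0)<\eta$. This function is nonnegative, and its second derivatives are bounded by those of $V$. So $|\nabla q(x_0)|\le C\sqrt\eta$, and $q(x)\le C_1\eta$ whenever $|x-x_0|\le\sqrt\eta$.

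Let $\Pi(x)$ be the spectral projection of $H(x)$ for $[E_0,E_0+2C_1\eta]$. For these $x$, Markov's inequality gives
$$
\frac12\le\langle\psi,\Pi(x)\psi\rangle\le\sum_{j\in\Lambda}\langle\delta_j,\Pi(x)\delta_j\rangle .
$$
Integrating over $x$, we find that
$$
(2n+1)\,\cN(E_0+2C_1\eta)\ge c\,\eta^{d/2}.
$$
Rescaling $\eta$ gives the stated bound.

Finally, $\cN$ vanishes to the left of $E_0$. If it were of class $C^s$ near $E_0$, Taylor's formula would give $\cN(E_0+\eta)=O(\eta^s)$. For $s>d/2$ this contradicts the bound just proved. \hfill$\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{vanhove}.} By Theorem \ref{main} and the same use of Taylor's formula, $\cN(E_0+\eta)=O(\eta^s)$ for every $s<d/2$. Theorem \ref{edge} gives the opposite estimate. \hfill$\Box$

\section{Concluding Remarks.}

{\bf 5.1.} Theorem \ref{main} concerns almost every potential. It makes no assertion about a prescribed potential, or about a family of trigonometric polynomials of fixed degree, since the polynomials $W$ in Section 3 have unbounded degree. The endpoint $s=d/2$ is also not decided here.

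\medskip
{\bf 5.2.} The proofs use (\ref{lin}) and (\ref{sim}) only for one pair $\tau,\theta$ sufficiently close to $d,1/d$, where the required closeness depends only on $d$. The results therefore hold for all $\omega$ satisfying these two conditions with such a pair. Our argument does not reach arbitrary Diophantine exponents.

\medskip
{\bf 5.3.} The assumption $d\ge2$ enters through the interval $1/\sigma<b<d$. For $d=1$ this interval is empty. In that case the cost of prescribing an analytic function on $n$ sites is exponential in $n$, and so is comparable to the accuracy that $n$ sites provide.

\end{document}
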